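\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist{nolistsep}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Uch}{Uch}
\DeclareMathOperator{\Jor}{Jor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
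\newcommand{\bY}{\mathbf Y}
\newcommand{\wbG}{\widetilde{\mathbf G}}
\newcommand{\wG}{\widetilde G}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\UU}{\mathbb U}

\title{Extensions of characters of finite reductive groups\\ and Galois automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite reductive group and $D$ a group of graph and field automorphisms of $G$. We construct a Jordan decomposition of the characters of $G\rtimes D$ that commutes with restriction, with automorphisms and with the full Galois group (Theorem B). It gives a uniform proof of Sp\"ath's Condition $A(\infty)$, together with the action of every Galois automorphism on the transversal and on the extensions provided by that condition (Theorem A). The proof uses the endoscopic equivalence of Lusztig and Yun, a rigidity property of Soergel bimodules, and traces of motives.
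\end{abstract}

\tableofcontents

\section{Introduction}

The reduction theorems for the counting conjectures raise two questions about a quasi-simple group $G$: how its automorphisms permute $\Irr(G)$, and which characters extend to their stabilizers. For groups of Lie type both were settled by Sp\"ath \cite[Thm A]{S23}, who completed the type-by-type proof of Condition $A(\infty)$. This condition says that the orbits of diagonal automorphisms on $\Irr(G)$ have a transversal which is stable under the group $E$ of graph and field automorphisms, and whose members extend to their stabilizers in $G\rtimes E$. It is an ingredient in the proof of the McKay conjecture \cite{CS}. Since then Feng and Wu \cite{FW} have proved its analogue for Brauer characters, and Arote and Mishra \cite{AM} have constructed, in characteristic $p\geq5$, a Jordan decomposition commuting with Harish-Chandra induction.

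Navarro's refinement of the McKay conjecture asks for more. One has to know how Galois automorphisms act on the transversal \emph{and on the extensions}, see \cite{NSV} and the criterion in \cite[\S3]{RSST}. A Galois-equivariant Jordan decomposition is known when the centre, or the relevant centralizer, is connected \cite{SV,SFTV}. The Galois action on characters has also been studied for symplectic and special orthogonal groups \cite{SFT} and in type $\mathrm A$ \cite{RSST}. Extensions have been treated for unipotent characters \cite{DM,RSST} and, very recently, in type $\mathrm C$ \cite{R}. We know of no general result covering, for instance, the spin groups. We treat here all connected reductive groups, all characters and all Galois automorphisms.

Let $\bG$ be a connected reductive group with a Frobenius endomorphism $F$, let $\bG\leq\wbG$ be a regular embedding, and put $G=\bG^F$, $\wG=\wbG^F$. Set
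\[
L=\Lin(\wG/G),\qquad \Gamma=L\rtimes E,\qquad \cG=\mathrm{Gal}(\Qb/\mathbb Q).
\]
Each Lusztig series of $\wG$ has a label $\fo$ and an endoscopic group $H_\fo$, dual to the centralizer of the corresponding semisimple element. The group $\Gamma\rtimes\cG$ permutes the $H_\fo$, see \ref{endo}. It therefore acts on the set $\UU$ of pairs $u=(\fo,\phi)$ with $\phi$ a unipotent character of $H_\fo$. By a theorem of Malle, $\phi$ has an extension $\wh\phi_u$ to $H_\fo\rtimes\Gamma_u$, see Lemma \ref{unip}. We choose these extensions $\Gamma$-equivariantly. Finally, we let $\sigma\in\cG$ act on the characters of $G\rtimes D$, for $D\leq E$, by
\begin{equation}\label{twist}
{}^\sigma\chi(x)=\sigma\bigl(\chi(t_\sigma^{-1}xt_\sigma)\bigr),
\end{equation}
where $t_\sigma$ is an explicit diagonal automorphism commuting with $E$, see \ref{groups}.

\begin{theo}\label{thmA}
There is an $E$-stable $\wG$-transversal $\TT$ in $\Irr(G)$, with an $E$-equivariant bijection $\UU/L\to\TT$, $u\mapsto\chi_u$, such that the following hold.
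\begin{enumerate}[(a)]
\item The character $\chi_u$ has an extension $\wh\chi_u$ to $G\rtimes E_{\chi_u}$. The map $u\mapsto\wh\chi_u$ is $E$-equivariant, and $E_{\chi_u}\cong\Gamma_u/L_u$.
\item Let $\sigma\in\cG$, and define $\mu\in\Lin(\Gamma_{\sigma u})$ by ${}^\sigma\wh\phi_u=\mu\,\wh\phi_{\sigma u}$. For $g\in\wG$ we have
\[
{}^\sigma\chi_u={}^g\chi_{\sigma u}\iff \lambda(g)=\mu(\lambda)\ \text{ for all }\lambda\in L_{\sigma u}.
\]
If $\mu$ is trivial on $L_{\sigma u}$, then moreover ${}^\sigma\wh\chi_u=\mu\,\wh\chi_{\sigma u}$.
\end{enumerate}
\end{theo}

For simple simply connected $\bG$, part (a) is Sp\"ath's theorem. The new information is part (b): the Galois action on $\TT$ and on its extensions is that on extensions of unipotent characters. One might hope for a simpler statement, namely a transversal stable under each Galois automorphism up to a fixed diagonal twist. This is false already for $\mathrm{Spin}_7(q)$, see Remark \ref{spin}.

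Theorem A follows from a Jordan decomposition for the groups $G\rtimes D$. Let $\Jor(G,D)$ be the set of $LD$-orbits of pairs $(\fo,\xi)$, where $\xi\in\Irr(H_\fo\rtimes(LD)_\fo)$ lies above a unipotent character of $H_\fo$. Let $\omega_\fo$ be the central character common to the series $\fo$.

\begin{theo}\label{thmB}
There are bijections $J_D\colon\Irr(G\rtimes D)\to\Jor(G,D)$, for all $D\leq E$, with the following properties.
\begin{enumerate}[(a)]
\item They commute with restriction to subgroups of $D$ and with multiplication by linear characters of $D$.
\item $J_{{}^\alpha\! D}({}^\alpha\chi)={}^\alpha J_D(\chi)$ for all $\alpha\in E\times\cG$.
\item Assume that $D$ fixes the image of $g\in\wG$ in $\bG_{\rm ad}$, and let $g$ act on $G\rtimes D$ by conjugation on $G$ and trivially on $D$. If $J_D(\chi)=(\fo,\xi)$, then $J_D({}^g\chi)=(\fo,\wh g\,\xi)$, where
\[
\wh g(\lambda d)=\lambda({}^dg)\;\omega_\fo\bigl(g\,({}^dg)^{-1}\bigr)\qquad(\lambda d\in(LD)_\fo).
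\]
\item There is a Jordan decomposition $\UU\to\Irr(\wG)$, $u\mapsto\wt\chi_u$, such that $\chi\in\Irr(G)$ lies below $\wt\chi_u$ if and only if $J_1(\chi)$ lies above $u$.
\end{enumerate}
\end{theo}

Part (c) describes the action of $t_\sigma$, so the twist in \eqref{twist} can be removed. For $D=1$ we obtain a Galois-equivariant form of \cite[Thm B]{S23}, with centralizers replaced by their duals.

Let us comment on the proof. The idea of comparing a Lusztig series with unipotent representations of $H_\fo$ through Hecke categories is due to Lusztig and Yun \cite{LY}. It was developed by Eteve \cite{E2} using categorical traces, and by Solleveld \cite{So} for disconnected algebraic groups. Our Theorem \ref{trace} is an additive variant of the description of representations as a centre or trace of the Hecke category \cite{Lu,E1,GRV}; we prove the form we need. What we add is the control of field and Galois automorphisms. It rests on three points.
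\begin{itemize}
\item Soergel bimodules embed in the Hecke category in essentially one way (Lemma \ref{rigid}). This makes the comparison equivariant up to a single scalar on each series.
\item That scalar is fixed by the Gelfand--Graev module. Whittaker models play a similar role in \cite{LY}.
\item Only a decomposition group of $\cG$ acts on $\ell$-adic sheaves. To reach all of $\cG$ we write the resulting characters as traces of endomorphisms of motives.
\end{itemize}
We do not consider exceptional isogenies or Brauer characters, and we prove nothing about the local side of the McKay--Navarro condition.

\medskip\noindent\textbf{Structure of the paper.}
Chapter \ref{sec2} fixes notation and states the results we quote. Chapter \ref{sec3} describes a Lusztig series in terms of Soergel bimodules. Chapter \ref{sec4} constructs an equivariant bimodule between $\wG$ and the groups $H_\fo$. Theorems A and B are deduced in Chapter \ref{sec5}.

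\section{Notation and previous results}\label{sec2}

Groups act on the left, and $X_m$ is the stabilizer of $m$ in $X$. We put $\FF=\overline{\FF}_p$, fix a prime $\ell\neq p$, and embed $\Qb$ in $\Lambda=\Qb_\ell$. Modules and sheaves have coefficients in $\Lambda$, except in \ref{galois}.

\subsection{Groups and automorphisms}\label{groups}

Choose an $F$-stable pinning of $\bG$. Then $F=\tau F_p^m$, where $F_p$ is the split Frobenius endomorphism over $\FF_p$ and $\tau$ is a pinned automorphism. Put $q=p^m$. Let $\Pi$ be any finite group of pinned automorphisms containing $\tau$ in its centre, and set
\[
\wh E=\Pi\times\langle F_p\rangle,\qquad E=\wh E/\langle F\rangle,\qquad \wh\Gamma=L\rtimes\wh E .
\]
For simple simply connected $\bG$ and maximal $\Pi$, the group $E$ is the group $E(G)$ of \cite{S23}. We take a regular embedding to which $\wh E$ extends, for instance the central product of $\bG$ and its pinned maximal torus over $\mathrm Z(\bG)$. Let $\bB=\bU\bT$ be the pinned Borel subgroup of $\wbG$ and $W$ the Weyl group. The group $\Gamma=\wh\Gamma/\langle F\rangle$ acts on the algebra $\Lambda\wG$ by
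\[
\lambda e\colon\ g\longmapsto\lambda({}^eg)^{-1}\,{}^eg .
\]

The sum of the simple root coordinates of an element of $\bU^F$ lies in $\FF_q$. Composing it with the trace to $\FF_p$ and a fixed non-trivial character of $\FF_p$ gives an $E$-invariant non-degenerate character $\psi$ of $\bU^F$. Its idempotent $e_\psi\in\Lambda\wG$ is fixed by $\Gamma$.

If $\sigma\in\cG$ raises $p$-th roots of unity to the power $k\in\FF_p^\times$, let $t_\sigma$ be the element of the adjoint torus on which every simple root takes the value $k$. It is fixed by $\wh E$, and
\begin{equation}\label{tpsi}
\psi({}^{t_\sigma}x)=\sigma(\psi(x))\qquad(x\in\bU^F).
\end{equation}
The use of such an element is standard, compare \cite{SFT,RSST}. We let $\cG$ act on $\Gamma$ through its action on the values of the elements of $L$.

\subsection{Lusztig series and endoscopic groups}\label{endo}

Consider the direct limit of the groups $\Irr(\bT^{F_p^n})$ along the norm maps. The groups $W$, $\wh E$ and $\cG$ act on it, and $L$ acts by multiplication. From now on $\fo$ denotes an $F$-stable $W$-orbit in this limit. If $\theta\in\fo$ and $wF\theta=\theta$, then $\theta$ defines a character of $\bT^{wF}$, hence a Deligne--Lusztig character $R_w(\theta)$. The constituents of these characters form the Lusztig series $\cE(\wG,\fo)$, and these series partition $\Irr(\wG)$ \cite[\S6]{DL}.

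Let $\Phi_\theta$ be the set of roots whose coroots are annihilated by $\theta$. As $\mathrm Z(\wbG)$ is connected, the stabilizer $W_\theta$ is the Weyl group of $\Phi_\theta$ \cite[Thm 5.13]{DL}. So for $\theta,\theta'\in\fo$ there is a unique $w\in W$ with $w\theta'=\theta$ and $w\Phi_{\theta'}^+=\Phi_\theta^+$. We call it \emph{minimal}. Products of minimal elements are minimal. They therefore identify consistently the based root data given by $\bT$ and $\Phi_\theta^+$, for $\theta\in\fo$. Let $\bH_\fo$ be the split pinned group over $\FF_p$ with this based root datum.

An element $\gamma=\lambda\pi F_p^d\in\wh\Gamma$, with $\pi\in\Pi$, induces a map $\bH_\fo\to\bH_{\gamma\fo}$. It is the product of $F_p^d$ and the pinned isomorphism given by $\pi\colon\Phi_\theta\to\Phi_{\gamma\theta}$. Similarly $\sigma\in\cG$ induces the pinned isomorphism $\bH_\fo\to\bH_{\sigma\fo}$ given by $\Phi_\theta=\Phi_{\sigma\theta}$. In particular $F$ induces a Frobenius endomorphism of $\bH_\fo$, and we set $H_\fo=\bH_\fo^F$. Then $\Gamma\rtimes\cG$ acts on the disjoint union of the $H_\fo$. On characters, $\sigma$ acts by transport along these maps and by conjugating values.

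Let $\cU_\fo$ be the sum of the simple components of $\Lambda H_\fo$ belonging to the set $\Uch(H_\fo)$ of unipotent characters, and put $\cU=\bigoplus_\fo\cU_\fo$. By Clifford theory, $\Jor(G,D)$ is the set of isomorphism classes of simple modules for the skew group algebra $\cU\rtimes LD$. Restriction in Theorem B(a) means restriction of these modules.

\begin{lem}\label{unip}
If $u=(\fo,\phi)\in\UU$, then $\phi$ extends to $H_\fo\rtimes\Gamma_u$.
\end{lem}

\begin{proof}
The character $\phi$ is pulled back from a unipotent character of $(\bH_\fo)_{\rm ad}^F$. This group is a direct product of groups $H_i$ of rational points of simple adjoint groups. The group $H_\fo\rtimes\Gamma_\fo$ maps to a product of wreath products of the groups $H_i\rtimes E(H_i)$. Unipotent characters of $H_i$ extend to their stabilizers in $H_i\rtimes E(H_i)$ by Malle's theorem \cite{Ma}, in the form of \cite[Thm 3.3]{S23}. This property passes to wreath products \cite[Lem.~3.6]{S23}.
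\end{proof}

\subsection{Monodromic kernels}\label{kernels}

Fix $\fo$. Until the end of Chapter \ref{sec3}, we let either $\bK=\wbG$ and $\theta,\theta'\in\fo$, or $\bK=\bH_\fo$ and $\theta=\theta'=1$. The letters $\bB,\bU,W$ refer to $\bK$, and $K=\bK^F$. In both cases $W_\theta$ is the Weyl group of $\bH_\fo$.

Let $\bY=\bK/\bB$. Each $\theta$ defines a multiplicative local system of rank one on $\bT$. A complex on $\bY^r$ \emph{twisted} by $(\theta_1,\dots,\theta_r)$ is a complex on $(\bK/\bU)^r$ that is $\bT^r$-equivariant against these local systems, see \cite[\S2]{LY}. It descends to $\bY$ in each variable where the twist is trivial. Let $\cD(\theta,\theta')$ be the $\bK$-equivariant derived category of complexes on $\bY^2$ twisted by $(\theta^{-1},\theta')$. We write $A_{ij}$ for the inverse image of $A$ under $(y_0,y_1,\dots)\mapsto(y_i,y_j)$. Convolution is $A*B=p_{02*}(A_{01}\otimes B_{12})$. Its unit $\one$ is supported on the diagonal, and its graded endomorphism ring is $R=H^*_{\bT}(\mathrm{pt})$.

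We write $\Hom^*$ for the sum of the morphism spaces over all shifts, and $\Hom$ for the sum over even shifts. Even shifts are suppressed from the notation.

Let $O_w\subseteq\bY^2$ be the $\bK$-orbit indexed by $w\in W$. It supports non-zero objects of $\cD(\theta,\theta')$ only if $w\theta'=\theta$. It then carries a twisted equivariant local system $\cN_w$ of rank one, which we place in degree $0$. Let $\Delta_w$, $\nabla_w$ and $I_w$ be its $!$-extension, its $*$-extension and its intermediate extension. An object is \emph{$\Delta$-filtered} if it is an iterated extension of even shifts of the $\Delta_w$, and similarly for $\nabla$. It is \emph{parity} if it is a direct sum of even shifts of the $I_w$. Parity objects, with the morphism spaces $\Hom$, form the category $\cP(\theta,\theta')$.

Let $\sS=\sS_\fo$ be the monoidal category of Bott--Samelson bimodules for $(W_\theta,R)$. Its objects are the words in the simple reflections $s$ of $W_\theta$. A word stands for the corresponding tensor product of the bimodules $B_s=R\otimes_{R^s}R$, and morphisms are all bimodule maps. The maps $\bH_\fo\to\bH_{\gamma\fo}$ act on $R$ and on the simple reflections, so they give strict monoidal isomorphisms $\sS_\fo\to\sS_{\gamma\fo}$. In particular $F$ acts on $\sS$.

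We use the following results of Lusztig and Yun \cite[\S\S3--5, 7--9]{LY}; see \cite[\S1.4]{LY} for their validity over $\FF$.
\begin{enumerate}[(P1)]
\item $\Hom^*(\Delta_w,\nabla_z)=0$ for $w\neq z$. For $w=z$ it is free of rank one, generated in degree $0$, for the left and the right action of $R$, and these actions differ by $w$. The object $\Delta_w$ is invertible with inverse $\nabla_{w^{-1}}$.
\item Parity objects are $\Delta$-filtered and $\nabla$-filtered. They are closed under convolution and have parity left and right duals. Convolution with them preserves $\Delta$-filtered objects and $\nabla$-filtered objects.
\item If $w$ is minimal, then $\Delta_w=I_w=\nabla_w$, and convolution with this object sends $I_z$ to $I_{wz}$ or $I_{zw}$. We call such objects \emph{minimal}. Their inverses and products are minimal, and their homogeneous automorphisms are scalars.
\item There is a fully faithful graded monoidal functor $\iota\colon\sS\to\cP(\theta,\theta)$ which is the identity on $R$ and sends $B_s$ to $I_s$. Each such $I_s$ is an extension of $\Delta_s$ and $\Delta_1$. Every parity object is a summand of a sum of objects in the image of $\iota$.
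\end{enumerate}
A functor as in (P4) will be called \emph{standard}.

\section{Lusztig series and Soergel bimodules}\label{sec3}

\subsection{Rigidity}

\begin{lem}\label{rigid}
Any two standard functors $\sS\to\cP(\theta,\theta)$ are related by a unique monoidal isomorphism of degree $0$.
\end{lem}

\begin{proof}
Let $\iota,\iota'$ be standard, and let $m_s\colon B_s\to R$ be the multiplication. In degree $0$ the spaces $\End(B_s)$ and $\Hom(B_s,R)$ have dimension one. So there is exactly one isomorphism $\iota B_s\to\iota'B_s$ of degree $0$ carrying $\iota m_s$ to $\iota'm_s$. The products of these isomorphisms are the only candidate, and it remains to prove that they are natural. Equivalently, we must show that a graded monoidal automorphism $\Phi$ of $\sS$ fixing the objects, $R$ and the $m_s$ is the identity.

By \cite{Li} and \cite[\S\S5--6]{EW}, the morphisms of $\sS$ are generated by $R$, the $m_s$, and the following maps, taken in this order:
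\[
\eta_s\colon R\to B_s,\qquad B_sB_s\to B_s,\qquad B_s\to B_sB_s,\qquad f_{s,t}\colon B_sB_t\cdots\to B_tB_s\cdots .
\]
Here $f_{s,t}$ is the morphism of degree $0$ between the two sides of a braid relation that preserves $1\otimes\dots\otimes1$. Each of these maps spans a homogeneous component of its morphism space, so $\Phi$ multiplies it by a scalar. For each of them, some composite with earlier generators is non-zero and can be expressed through earlier generators alone. Indeed $m_s\eta_s$ is the simple root, and the next two maps have $\eta_s$ as unit and $m_s$ as counit. The composite of $f_{s,t}$ with a multiplication map is non-zero on $1\otimes\dots\otimes1$, and the Jones--Wenzl relation \cite[\S5]{EW} expresses it through the earlier generators. Hence all the scalars are $1$.
\end{proof}

In particular, every diagram of monoidal isomorphisms of degree $0$ between standard functors commutes. We will use this without further mention.

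\subsection{Twisted traces}\label{traces}

A \emph{trace} on $\sS$ is a linear functor $T$ to vector spaces, together with natural isomorphisms $\kappa_{C,A}\colon T(CA)\to T(A\,FC)$ such that
\begin{equation}\label{mult}
\kappa_{\one,A}=\mathrm{id},\qquad \kappa_{CC',A}=\kappa_{C',A\,FC}\circ\kappa_{C,C'A}.
\end{equation}
We often drop the second index. A morphism of traces is a natural transformation commuting with $\kappa$.

Define a category $\cT$ with the same objects as $\sS$ by the coend
\[
\cT(A,B)=\int^{C,C'}\Hom(A,\,C\,B\,FC')\otimes\Hom(C'C,\one).
\]
Thus $\cT(A,B)$ is spanned by symbols $[f,\varepsilon]$, modulo moving morphisms of $C$ or of $C'$ from one entry to the other. Composition inserts one symbol into the other: the first entries are nested, and so are the second. Any trace becomes a functor on $\cT$ if $[f,\varepsilon]$ acts as
\begin{equation}\label{act}
T(A)\xrightarrow{\ f\ }T(C\,B\,FC')\xrightarrow{\ \kappa_C\ }T(B\,FC'\,FC)\xrightarrow{\ F\varepsilon\ }T(B).
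\end{equation}
This follows from naturality and \eqref{mult}. Conversely, $\kappa_{C,A}$ is the action of a symbol: take for $C'$ the dual of $C$, for $f$ the coevaluation and for $\varepsilon$ the evaluation. So morphisms of traces are the same as morphisms of functors on $\cT$.

We now construct traces geometrically. Direct image by $F$ is an equivalence $\cD(\theta,\theta')\to\cD(F\theta,F\theta')$ commuting with convolution. Let $\delta\colon\bY\to\bY^2$, $y\mapsto(y,Fy)$. For $A\in\cD(\theta,F\theta)$ the complex $\delta^*A$ is untwisted, and
\[
\ch(A)=H^*(\bY,\delta^*A)
\]
is a finite-dimensional graded $K$-module. The module $\ch(\Delta_w)$ is an isotypic part of the cohomology of a Deligne--Lusztig variety. We normalize the local system attached to $\theta$ so that its Euler characteristic is $R_w(\theta)$.

For $C\in\cD(\theta,\theta')$ and $A\in\cD(\theta',F\theta)$, base change gives
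\[
\ch(C*A)=H^*\bigl(\bY^2,\,C(y_0,y_1)\otimes A(y_1,Fy_0)\bigr),
\]
and similarly for $\ch(A*FC)$. The universal homeomorphism $(y_0,y_1)\mapsto(y_1,Fy_0)$ identifies the two complexes. This gives natural $K$-isomorphisms $\kappa_{C,A}\colon\ch(C*A)\to\ch(A*FC)$ satisfying \eqref{mult}.

Choose a standard functor $\iota$ and a minimal object $M\in\cP(\theta,F\theta)$. By (P3) the functor $C\mapsto M*F\iota(F^{-1}C)*M^{-1}$ is standard. Lemma \ref{rigid} therefore gives canonical isomorphisms $M*F\iota(C)\cong\iota(FC)*M$. Hence
\[
T_{\theta,M}(A)=\ch(\iota(A)*M)
\]
is a trace on $\sS$ with values in $K$-modules. It does not depend on $\iota$, up to canonical isomorphism.

\subsection{Full faithfulness}

\begin{lem}\label{coend}
Let $X,N\in\cD(\theta,\theta)$, with $X$ $\Delta$-filtered and $N$ $\nabla$-filtered. Then composition induces a bijection
\[
\int^{C\in\cP(\theta,\theta)}\Hom(X,C)\otimes\Hom(C,N)\longrightarrow\Hom(X,N).
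\]
\end{lem}

\begin{proof}
Call an object $N'$ \emph{even} if $\Hom^*(\Delta_z,N')$ is concentrated in even degrees for all $z$. Then the same holds for $\Hom^*(X',N')$ whenever $X'$ is $\Delta$-filtered. Objects that are $\nabla$-filtered are even by (P1).

Let $N'$ be even. The cone of $\Delta_z\to I_z$ is $\Delta$-filtered, so $\Hom(I_z,N')\to\Hom(\Delta_z,N')$ is onto. The target is finitely generated over $R$. So there is a parity object $C_0$ and a map $C_0\to N'$ which is onto on every $\Hom(\Delta_z,-)$. Its fibre is again even.

Applying this twice gives parity objects and maps $C_1\to C_0\to N$ such that
\[
\Hom(X',C_1)\to\Hom(X',C_0)\to\Hom(X',N)\to0
\]
is exact for every $\Delta$-filtered $X'$. This applies to $X$ and to all parity objects. The lemma holds for $C_0$ and $C_1$ in place of $N$ by Yoneda's lemma, and coends are right exact. The claim follows.
\end{proof}

\begin{theorem}\label{trace}
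Let $T=T_{\theta,M}$. For all objects $A,B$ of $\sS$, the map
\[
\cT(A,B)\longrightarrow\Hom_K(T(A),T(B))
\]
is bijective, and the target is concentrated in even degrees.
\end{theorem}

\begin{proof}
We write $A,B$ for the parity objects $\iota(A)*M$, $\iota(B)*M$. By (P4),
\[
\cT(A,B)=\int^{C,C'\in\cP(\theta,\theta)}\Hom(A,\,C*B*FC')\otimes\Hom(C'*C,\one).
\]
Refine the Bruhat order to a total order. It defines a filtration of $\bY^2$ by closed subsets, with strata the $O_x$. We will filter both sides accordingly.

\smallskip\emph{Step 1: the expected subquotients.}
For $x\in W_\theta$ put
\[
N_x=\Hom^*(A,\,\nabla_x*B*F\nabla_{x^{-1}}).
\]
We identify the endomorphism rings of $\nabla_x$ and, by transposition, of $\nabla_{x^{-1}}$ with $H^*_\bK(O_x)=R$. Then $N_x$ is an $R\otimes R$-module. Let $r_1,\dots,r_n$ be a basis of the degree $2$ part of $R$, and put $a_i=r_i\otimes1-1\otimes Fr_i$. We claim that $N_x$ is even and that $a_1,\dots,a_n$ is a regular sequence on it.

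By (P1) we have $N_x=\Hom^*(\Delta_{x^{-1}}*A,\,B*F\nabla_{x^{-1}})$. The first argument is $\Delta$-filtered and the second is $\nabla$-filtered. So $N_x$ has a finite filtration whose subquotients are even shifts of modules $\Hom^*(\Delta_z,\nabla_z)\cong R$. Up to elements of $W$, the two factors of $R\otimes R$ act through the left and the right action of $R$. They therefore preserve the filtration, and on each subquotient $a_i$ acts as multiplication by $(w_1-w_2F)r_i$, for some $w_1,w_2\in W$ independent of $i$. In degree $2$ the eigenvalues of $w_1^{-1}w_2F$ are roots of unity times $q^{-1}$, so $w_1-w_2F$ is invertible. The sequence is thus regular on each subquotient, hence on $N_x$.

We put $Q_x=N_x/(a_1,\dots,a_n)N_x$ for $x\in W_\theta$, and $Q_x=0$ otherwise.

\smallskip\emph{Step 2: the target.}
Let $a=\delta^*A$ and $b=\delta^*B$, and let $p_0,p_1\colon\bY^2\to\bY$ be the projections. By adjunction,
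\[
\Hom_K(\ch A,\ch B)=\Hom^*(p_0^*a,\,p_1^!b)^K .
\]
Consider the filtration by supports. As $p_1\colon O_x\to\bY$ is smooth, the term belonging to $O_x$ is $H_x=\Hom^*_{O_x}(p_0^*a,p_1^*b)^K$. We show that $H_x\cong Q_x$.

View $A$ and $B$ as complexes on $\bK$, and let $\mathcal H$ be the complex $\mathcal Hom\bigl(A(g),B(\dot x^{-1}gF(\dot x))\bigr)$ on $\bK$. Write $O_x=\bK/\bB_x$ with $\bB_x=\bB\cap{}^x\bB$. The Lang map is \'etale and identifies $K\backslash\bK$ with $\bK$. Hence
\[
H_x=H^*_{\bB_x}(\bK,\mathcal H),
\]
where $\bB_x$ acts by $F$-conjugation.

If $x\notin W_\theta$, then $\mathcal H$ is equivariant for left translation by $\bT$ against a non-trivial local system. So $H^*(\bK,\mathcal H)=0$, and $H_x=0$.

If $x\in W_\theta$, then $\mathcal H$ is equivariant for left and right translation by $\bB_x\times F(\bB_x)$. The object $\nabla_x*B*F\nabla_{x^{-1}}$ is a $*$-direct image from the variety of all $(y_0,y_1,y_2,y_3)$ with $(y_0,y_1)\in O_x$ and $(y_3,y_2)\in F(O_x)$. The quotient of this variety by $\bK$ is $\bB_x\backslash\bK/F(\bB_x)$. Adjunction gives
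\[
N_x=H^*_{\bB_x\times F(\bB_x)}(\bK,\mathcal H).
\]
Restriction to the subvariety $y_3=Fy_0$, $y_2=Fy_1$ is then the map $N_x\to H_x$ that restricts equivariance to the graph of $F$. Unipotent radicals do not affect equivariant cohomology. The graph of $F$ in $\bT\times\bT$ is cut out by characters whose Chern classes span the same space as the $a_i$. By Step 1 and the Gysin sequences, $N_x\to H_x$ induces an isomorphism $Q_x\cong H_x$.

All the $H_x$ are thus even, and the long exact sequences of the filtration break up. So the target is even and has a filtration with subquotients $Q_x$.

\smallskip\emph{Step 3: the source.}
By adjunction, a morphism $\varepsilon\colon C'*C\to\one$ is the same as an equivariant morphism
\[
\varepsilon^\sharp\colon C_{01}\otimes C'_{10}\to p_1^!\Lambda
\]
on $\bY^2$. Filter the space of these by supports. On $O_x$ the objects $C_{01}$ and $C'_{10}$ are sums of even shifts of $\cN_x$ and $\cN_x^{-1}$. So the terms are even, and the subquotient belonging to $O_x$ is
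\[
\Hom(C,\nabla_x)\otimes_R\Hom(C',\nabla_{x^{-1}})
\]
for $x\in W_\theta$, and zero otherwise. This filtration is functorial in $C$ and $C'$, so it induces a filtration of $\cT(A,B)$. The subquotient of the latter belonging to $x$ is a quotient of
\begin{equation}\label{piece}
\int^{C,C'}\Hom(A,\,C*B*FC')\otimes\bigl(\Hom(C,\nabla_x)\otimes_R\Hom(C',\nabla_{x^{-1}})\bigr).
\end{equation}

Replace $\otimes_R$ by $\otimes$ for a moment. Apply Lemma \ref{coend} to the variable $C$ with $X=A*(B*FC')^\vee$, and then to $C'$ with $X=F^{-1}(B^\vee*\Delta_{x^{-1}}*A)$, where ${}^\vee$ denotes the appropriate dual. This shows that $f\otimes v\otimes v'\mapsto(v*B*Fv')\circ f$ identifies the coend with $N_x$. Restoring $\otimes_R$ amounts to dividing by the $a_i$. So \eqref{piece} is $Q_x$.

\smallskip\emph{Step 4: comparison.}
By adjunction, $f\colon A\to C*B*FC'$ is a morphism
\[
A_{03}\to C_{01}\otimes B_{12}\otimes(FC')_{23}
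\]
on $\bY^4$. Restrict it to $y_3=Fy_0$, $y_2=Fy_1$ and compose with $\varepsilon^\sharp$. We get
\begin{equation}\label{corr}
p_0^*a\longrightarrow C_{01}\otimes C'_{10}\otimes p_1^*b\longrightarrow p_1^!\Lambda\otimes p_1^*b=p_1^!b .
\end{equation}
This element of the target is the action of $[f,\varepsilon]$. Indeed, in \eqref{act} the map $\kappa_C$ replaces the variable $y_0$ by $y_3=Fy_0$. The map $F\varepsilon$ then restricts to $y_2=Fy_1$, applies $\varepsilon^\sharp$, and integrates over $y_3$, that is, over $y_0$.

If $\varepsilon^\sharp$ is supported on a closed union $Z$ of orbits, so is \eqref{corr}. Suppose that $O_x$ is open in $Z$ and that $\varepsilon^\sharp$ restricts to $v\otimes v'$ on $O_x$. Then \eqref{corr} restricts on $O_x$ to the image in $H_x$ of $(v*B*Fv')\circ f\in N_x$. So our map respects the filtrations, and the composite
\[
Q_x\twoheadrightarrow\mathrm{gr}_x\,\cT(A,B)\longrightarrow H_x
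\]
is the isomorphism of Step 2. The map is therefore bijective on all subquotients, hence bijective.
\end{proof}

\section{An equivariant Jordan decomposition}\label{sec4}

\subsection{The bimodule}

For each $\fo$ choose $\theta\in\fo$ and a minimal object $M$, and let $T_\fo=T_{\theta,M}$ be the trace attached to $\wbG$. Let $T'_\fo=T_{1,\one}$ be the trace attached to $\bH_\fo$. Both are traces on the same category $\sS_\fo$. Let $V_\fo$ be the space of all morphisms of traces $T'_\fo\to T_\fo$, disregarding the gradings. It is a $(\wG,H_\fo)$-bimodule.

Let $w_F$ be the minimal element with $w_FF\theta=\theta$. We write $R^{H}_w$ for the unipotent Deligne--Lusztig characters of $H_\fo$. Let $\epsilon_\fo$ be $-1$ raised to the sum of the $\FF_q$-ranks of $\wbG$ and $\bH_\fo$. Let $e_\fo\in\Lambda H_\fo$ be the idempotent of the trivial character of the pinned Borel subgroup.

\begin{prop}\label{morita}
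There is a bijection $\Uch(H_\fo)\to\cE(\wG,\fo)$, $\phi\mapsto\wt\chi_\phi$, such that $V_\fo\cong\bigoplus_\phi\wt\chi_\phi\otimes\phi^*$. It satisfies
\begin{equation}\label{jordan}
\langle\wt\chi_\phi,R_{ww_F}(\theta)\rangle=\epsilon_\fo\,\langle\phi,R_w^H\rangle\qquad(w\in W_\theta).
\end{equation}
The space $V_\fo$ is concentrated in degrees of one parity, and $e_\psi V_\fo e_\fo$ is a line.
\end{prop}

\begin{proof}
All constituents of $T_\fo(A)$ lie in $\cE(\wG,\fo)$, by (P2) and \cite[Thm 6.2]{DL}. Taking Euler characteristics of stalks turns convolution into the product of $\mathbb ZW$. So by (P4), if $A$ is the word $s_1\cdots s_r$ and $\prod_i(1+s_i)=\sum_w n_ww$, then the Euler characteristics of $T_\fo(A)$ and $T'_\fo(A)$ are
\begin{equation}\label{euler}
\sum_wn_wR_{ww_F}(\theta)\qquad\text{and}\qquad\sum_wn_wR^H_w .
\end{equation}
Let $P$ be the formal direct sum of all words whose length is at most that of the longest element of $W_\theta$. The corresponding products $\prod_i(1+s_i)$ span $\mathbb ZW_\theta$. Hence $T_\fo(P)$ contains every member of $\cE(\wG,\fo)$, and $T'_\fo(P)$ contains every unipotent character.

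By Theorem \ref{trace}, the algebra $\mathcal A=\cT(P,P)$ is the commutant both of $\wG$ on $T_\fo(P)$ and of $H_\fo$ on $T'_\fo(P)$. Also, every object of $\cT$ is a retract of a sum of copies of $P$. So $V_\fo=\Hom_{\mathcal A}(T'_\fo(P),T_\fo(P))$. Matching characters that belong to the same simple $\mathcal A$-module gives the bijection and the decomposition of $V_\fo$. Moreover $\wt\chi_\phi$ and $\phi$ have the same multiplicity in $T_\fo(A)$ and $T'_\fo(A)$, for every $A$.

By the evenness in Theorem \ref{trace}, each character occurs in degrees of one parity only. So \eqref{euler} gives \eqref{jordan} up to a sign depending only on $\phi$. This sign is the parity of the summand $\wt\chi_\phi\otimes\phi^*$. To determine it, recall from \cite[\S7]{DL} that
\[
\wt\chi_\phi(1)=\frac1{|W_\theta|}\sum_w\langle\wt\chi_\phi,R_{ww_F}(\theta)\rangle\,R_{ww_F}(\theta)(1),
\qquad
R_{ww_F}(\theta)(1)=\epsilon_\fo\frac{|\wG|_{p'}}{|H_\fo|_{p'}}R^H_w(1).
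\]
The first formula has an analogue for $\phi(1)$. As character degrees are positive, the sign is $\epsilon_\fo$.

Finally, $\cE(\wG,\fo)$ contains exactly one constituent of the Gelfand--Graev character, with multiplicity one. It is the average of the $R_{ww_F}(\theta)$, each multiplied by the sign of its degree \cite[Thm 10.7]{DL}. The Steinberg character $\mathrm{St}$ of $H_\fo$ is given by the same formula. By \eqref{jordan}, this constituent is $\wt\chi_{\mathrm{St}}$. Since $\mathrm{St}$ has exactly one line fixed by the Borel subgroup, $e_\psi V_\fo e_\fo$ is a line.
\end{proof}

Thus $V=\bigoplus_\fo V_\fo$ induces a Morita equivalence between $\Lambda\wG$ and $\cU$.

\subsection{The action of automorphisms}\label{autos}

We first compare different choices $(\theta,M)$ and $(\theta',M')$ for the same $\fo$. Take a minimal object $N\in\cP(\theta',\theta)$ and a homogeneous isomorphism $N*M*FN^{-1}\cong M'$. Conjugation by $N$ carries standard functors to standard functors. So $\kappa_N^{-1}$ gives isomorphisms
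\[
\ch(\iota(A)*M)\longrightarrow\ch(N*\iota(A)*M*FN^{-1})\cong\ch(\iota'(A)*M').
\]
They commute with $\kappa$, because $\kappa_{N*C*N^{-1}}=\kappa_{N^{-1}}\kappa_C\kappa_N$ by \eqref{mult}. We call the resulting isomorphism of traces $T_{\theta,M}\to T_{\theta',M'}$ a \emph{comparison map}. By (P3) it is unique up to a scalar. By \eqref{mult}, a composite of comparison maps is a comparison map.

Each $\gamma\in\wh\Gamma$ gives equivalences $\cD(\theta,\theta')\to\cD(\gamma\theta,\gamma\theta')$. For $\gamma\in\wh E$ we use direct image. An element $\lambda\in L$ defines an $F$-stable multiplicative local system on the torus $\wbG/\bG$, and we tensor with its inverse image under $(g\bU,g'\bU)\mapsto g^{-1}g'\bG$. These equivalences define an action of $\wh\Gamma$ that commutes with convolution and with $F$.

They come with isomorphisms $\ch(A)\to\ch(\gamma A)$ which are multiplicative in $\gamma$, commute with $\kappa$, and carry the action of $a\in\Lambda\wG$ to that of $\gamma(a)$. For $\wh E$ this is transport of structure. For $\lambda$ it holds because the Lang map trivializes the local system, with $\wG$ acting on it through $\lambda$.

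If $\iota$ is standard, so is $\gamma\iota\gamma^{-1}$. We therefore obtain an isomorphism of traces $T_{\theta,M}(A)\to T_{\gamma\theta,\gamma M}(\gamma A)$. Composing it with a comparison map gives
\[
\Psi_\gamma\colon T_\fo(A)\longrightarrow T_{\gamma\fo}(\gamma A),
\]
which is well defined up to one scalar, independent of $A$. As $\gamma$ carries comparison maps to comparison maps, $\Psi_\gamma\Psi_{\gamma'}$ is a scalar multiple of $\Psi_{\gamma\gamma'}$ on each $T_\fo$. Likewise, transport along $\bH_\fo\to\bH_{\gamma\fo}$ gives $\Psi'_\gamma\colon T'_\fo(A)\to T'_{\gamma\fo}(\gamma A)$.

\begin{prop}\label{action}
The maps $V_\fo\to V_{\gamma\fo}$, $v\mapsto\Psi_\gamma v\Psi_\gamma'^{-1}$, can be rescaled so that they define an action of $\Gamma$ on $V$ for which $\Gamma_\fo$ fixes the line $e_\psi V_\fo e_\fo$ pointwise. We have
\[
\gamma(avb)=\gamma(a)\gamma(v)\gamma(b)\qquad(a\in\Lambda\wG,\ v\in V,\ b\in\cU).
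\]
Up to isomorphism, this equivariant bimodule depends only on $\wbG$, $\bB$, $\bT$, the action of $\wh\Gamma$, and $\psi$.
\end{prop}

\begin{proof}
The displayed formula holds by construction. As $\gamma(e_\psi)=e_\psi$ and $\gamma(e_\fo)=e_{\gamma\fo}$, our maps permute the lines $e_\psi V_\fo e_\fo$. Choose a non-zero vector $v_\fo$ in each line and rescale so that $\gamma(v_\fo)=v_{\gamma\fo}$. The maps were multiplicative up to scalars, so they now define an action of $\wh\Gamma$.

We show that $F$ acts trivially. For $X\in\cD(\theta,F\theta)$, the transport map $\ch(X)\to\ch(FX)$ is $\kappa_{X,\one}$, since both are induced by $F\colon\bY\to\bY$. For $X=\iota(A)*M$ this equals $\kappa_M\circ\kappa_{\iota(A)}$. The comparison map $T_{F\theta,FM}\to T_{\theta,M}$ may be formed with $N=M$, and is then given by $\kappa_M^{-1}$. So $\Psi_F$ is a scalar multiple of the structure map $\kappa_{A,\one}\colon T_\fo(A)\to T_\fo(FA)$. The same holds for $\Psi'_F$. Elements of $V_\fo$ commute with $\kappa$, so $F$ acts on $V_\fo$ as a scalar. This scalar is $1$ because $F$ fixes $v_\fo$.

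Other choices of $\theta$, $M$ and $v_\fo$ give an isomorphic result: use the comparison maps, rescaled to match the vectors $v_\fo$.
\end{proof}

\subsection{The action of Galois automorphisms}\label{galois}

For $\gamma\in\Gamma_\fo$, $g\in\wG$ and $h\in H_\fo$, let $\beta_\fo(g,h,\gamma)$ be the trace of $v\mapsto g\,\gamma(v)\,h$ on $V_\fo$. By Proposition \ref{action} it does not depend on our choices.

\begin{prop}\label{gal}
The function $\beta_\fo$ has values in $\Qb$. For all $\sigma\in\cG$,
\[
\sigma\bigl(\beta_\fo(g,h,\gamma)\bigr)=\beta_{\sigma\fo}({}^{t_\sigma}g,\,{}^\sigma h,\,{}^\sigma\gamma).
\]
\end{prop}

For $\sigma\in\mathrm{Gal}(\Lambda/\mathbb Q_\ell)$ one can simply apply $\sigma$ to the coefficients of all sheaves. That case is the one needed for the McKay--Navarro condition at the prime $\ell$. For arbitrary $\sigma$ we use constructible \'etale motives with coefficients in $\Qb$, on quotient stacks over $\FF$. We need the following facts, see \cite{CD16,CD19} for schemes and \cite[\S2]{RS} for stacks.
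\begin{enumerate}[(M1)]
\item Motives have tensor products, inverse images, and direct images along representable maps. These satisfy base change, the projection formula, localization, purity, homotopy invariance, \'etale descent and invariance under universal homeomorphisms. The $\ell$-adic realization $\rho$ commutes with them.
\item The group $\cG$ acts on motives through the coefficients, and commutes with these operations.
\item Constructible motives over $\FF$ are dualizable. The motivic cohomology $H^j(\FF,\Qb(i))$ is $\Qb$ for $i=j=0$, and zero otherwise.
\end{enumerate}
The first step below is the d\'evissage used for equivariant Tate motives in \cite{SVW}.

\begin{proof}[Proof of Proposition \ref{gal}]
We trivialize the $\ell$-adic Tate twist. Multiplicative local systems on tori are summands of direct images of the constant sheaf along finite \'etale isogenies. By (M1), the definitions of $\cD(\theta,\theta')$, $\Delta_w$, $\nabla_w$, convolution, $\ch$, $\kappa$ and the action of $\wh\Gamma$ therefore make sense for motives, and $\rho$ preserves them.

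\smallskip\emph{Step 1: parity objects are defined over $\Qb$.}
Let $s$ be a simple reflection of $W$. If $s\in W_\theta$, the motive $\cN_s$ extends to a twisted local system $I_s$ on $\overline{O}_s$. Otherwise it is a non-trivial Kummer motive near the boundary, so $\Delta_s=\nabla_s$, and we call this motive $I_s$.

Suppose that $ws>w$. In the first case $\Delta_w*I_s$ is an extension of $\Delta_{ws}$ and $\Delta_w$, and $\Delta_{ws}*I_s$ is a twist and shift of it. In the second case $\Delta_w*I_s=\Delta_{ws}$, and $\Delta_{ws}*I_s$ is a twist and shift of $\Delta_w$. These are the rank one computations of \cite[\S3]{LY}. They use only localization, homotopy invariance and the vanishing of the cohomology of non-trivial Kummer systems on $\mathbb G_m$, so they hold for motives. The same is true for $\nabla$. Thus every product of the $I_s$ is an iterated extension of twists and shifts of the $\Delta_w$, and also of the $\nabla_w$.

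For two such products $X,X'$ and any $n$, the map
\[
\bigoplus_i\Hom\bigl(X,X'(i)[n]\bigr)\otimes_{\Qb}\Lambda\longrightarrow\Hom^n(\rho X,\rho X')
\]
is bijective, where on the left we take ordinary morphisms of motives. By the five lemma it suffices to check this for $X=\Delta_w$ and $X'=\nabla_z$. If $w\neq z$, both sides vanish. If $w=z$, both are the degree $n$ part of the polynomial ring on the Chern classes of characters of $\bT$, by (M3) and the projective bundle formula.

From now on we allow morphisms $X\to X'(i)[2j]$ for all $i,j$, and we split idempotents. Every $\ell$-adic parity object is a summand of a sum of products of the $I_s$, and $\Qb$ is algebraically closed. So we have obtained $\Qb$-forms of the categories $\cP(\theta,\theta')$, consisting of motives and stable under convolution and $\wh\Gamma$.

\smallskip\emph{Step 2: the construction lifts to motives.}
Let $\sS_{\Qb}$ be the category of Bott--Samelson bimodules over $\Qb$. Choose a standard functor $\iota$ such that $\iota B_s$ and $\iota m_s$ are defined over $\Qb$. By the proof of Lemma \ref{rigid}, the image of each further generator lies on a line defined over $\Qb$, and is determined on that line by a non-trivial linear equation over $\Qb$. So $\iota$ maps $\sS_{\Qb}$ into the $\Qb$-form. The isomorphisms of Lemma \ref{rigid} between such functors are then defined over $\Qb$. The minimal objects and the isomorphisms between them in \ref{autos} can be chosen over $\Qb$ too.

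Consequently $T_\fo(P)$ and $T'_\fo(P)$ are realizations of motives $\mathbb M$ and $\mathbb M'$ over $\FF$. The actions of $\wG$, of $H_\fo$ and of $\mathcal A_{\Qb}=\cT_{\Qb}(P,P)$ lift to these motives. So do $\Psi_\gamma$ and $\Psi'_\gamma$, for $\gamma\in\wh\Gamma_\fo$. Coends commute with extension of scalars, so $\mathcal A_{\Qb}$ is a $\Qb$-form of $\mathcal A$, and it is semisimple.

\smallskip\emph{Step 3: traces.}
Let $\varpi\in\mathcal A_{\Qb}\otimes\mathcal A_{\Qb}^{\rm op}$ be the sum over the simple components of $\frac1n\sum_{i,j}e_{ij}\otimes e_{ji}$, where the $e_{ij}$ are matrix units and $n$ is the size of the component. It is independent of the choice of matrix units, and it projects the space of linear maps $T'_\fo(P)\to T_\fo(P)$ onto $V_\fo$.

For $a\in\Qb\wG$ and $b\in\Qb H_\fo$, let $\tau(a,b,\gamma)$ be the categorical trace of the endomorphism of $\mathbb M\otimes\mathbb M'^\vee$ that realizes to
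\[
v\longmapsto a\,\Psi_\gamma\,\varpi(v)\,\Psi_\gamma'^{-1}\,b .
\]
By (M3) this trace is defined and lies in $\Qb$. Realization turns it into the supertrace. By Proposition \ref{morita}, that is the trace on $V_\fo$ up to a sign depending only on $\fo$. The normalization in Proposition \ref{action} therefore gives
\[
\beta_\fo(g,h,\gamma)=\frac{\tau(g,h,\gamma)}{\tau(e_\psi,e_\fo,\gamma)}\in\Qb .
\]

Now apply $\sigma$ to all the motivic data, using (M2). It fixes the Chern classes of characters, so it carries standard functors for $\theta$ to standard functors for $\sigma\theta$. We obtain admissible data for $\sigma\fo$, ${}^\sigma\gamma$ and the character $\sigma\circ\psi$, with $\varpi$ going to the corresponding idempotent. All categorical traces are conjugated by $\sigma$. Indicating the dependence on $\psi$ by a superscript, we get
\[
\sigma\bigl(\beta^\psi_\fo(g,h,\gamma)\bigr)=\beta^{\sigma\circ\psi}_{\sigma\fo}(g,{}^\sigma h,{}^\sigma\gamma).
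\]
Conjugation by $t_\sigma$ preserves $\bB$, is trivial on $\bT$ and commutes with $\wh\Gamma$. By \eqref{tpsi} it carries $\sigma\circ\psi$ to $\psi$. By the last assertion of Proposition \ref{action}, the right-hand side equals $\beta^\psi_{\sigma\fo}({}^{t_\sigma}g,{}^\sigma h,{}^\sigma\gamma)$.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec5}

\begin{proof}[Proof of Theorem B]
Let $D\leq E$. For a $\cU\rtimes LD$-module $N$, let $LD$ act diagonally on $\wt N=V\otimes_\cU N$. By Propositions \ref{morita} and \ref{action}, $N\mapsto\wt N$ is an equivalence onto the category of $\Lambda\wG\rtimes LD$-modules.

In any module for $\Lambda\wG\rtimes LD$, the eigenspaces of $L$ are permuted simply transitively by $\wG/G$. So taking $L$-fixed points is an equivalence onto the category of $G\rtimes D$-modules, whose inverse is induction to $\wG\rtimes D$. We define $J_D$ by requiring that it send the character of $\wt N^L$ to $N$, for every simple $N$.

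Both equivalences commute with restriction to subgroups of $D$, with tensoring by characters of $D$, and with conjugation by $E$. This gives (a), and (b) for $\alpha\in E$. Put $\wt\chi_{(\fo,\phi)}=\wt\chi_\phi$. This is a Jordan decomposition by \eqref{jordan}. For $D=1$ the $\wG$-module $\wt N$ is induced from $\wt N^L$, and (d) follows.

Write $N_\fo=\cU_\fo N$. The character $\chi$ of $\wt N^L$ is given, for $g\in G$ and $d\in D$, by
\[
\chi(gd)=\frac1{|L|}\sum_{\gamma\in Ld}\ \sum_{\fo=\gamma\fo}\ \frac1{|H_\fo|}\sum_{h\in H_\fo}\beta_\fo(g,h^{-1},\gamma)\,\Tr(h\gamma\mid N_\fo).
\]
Applying $\sigma\in\cG$ and Proposition \ref{gal} shows that $\sigma(\chi(gd))$ is the value at $({}^{t_\sigma}g)d$ of the character attached to ${}^\sigma N$. By \eqref{twist}, this is (b) for $\alpha=\sigma$.

Let $g$ be as in (c). Conjugation by $g$ on $\Lambda\wG$ commutes with $LD$, and twisting $\wt N$ by it has the effect of twisting $\wt N^L$ by $g$. Multiplication by $g$ identifies the twisted module with the $\wG$-module $\wt N$, on which $\gamma=\lambda d$ now acts as
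\[
g\gamma g^{-1}=\lambda({}^dg)\;g\,({}^dg)^{-1}\,\gamma .
\]
The element $g\,({}^dg)^{-1}$ is central. So on the component belonging to $\fo$, the action of $\gamma\in(LD)_\fo$ is multiplied by $\wh g(\gamma)$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $u=(\fo,\phi)\in\UU$, and let $D\cong\Gamma_u/L_u$ be the image of $\Gamma_u$ in $E$. It is the stabilizer in $E$ of the $L$-orbit of $u$. View $\wh\phi_u$ as a $\cU\rtimes\Gamma_u$-module and induce it to $\cU\rtimes LD$. The result is simple by Clifford theory. Let $\wh\chi_u\in\Irr(G\rtimes D)$ correspond to it under $J_D$.

Since $L\Gamma_u=LD$, the restriction of this module to $\cU\rtimes L$ is induced from the restriction of $\wh\phi_u$ to $H_\fo\rtimes L_u$. It is therefore simple. By Theorem B(a), the restriction $\chi_u$ of $\wh\chi_u$ to $G$ is irreducible. The $\wh\phi_u$ were chosen $\Gamma$-equivariantly. So $\wh\chi_u$ depends only on the $L$-orbit of $u$, and by Theorem B(b) it does so $E$-equivariantly.

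By Gallagher's theorem, the elements of $\Jor(G,1)$ above $u$ are obtained, each once, by multiplying $\wh\phi_u$ by a linear character of $L_u$ before inducing. Each such character has the form $\lambda\mapsto\lambda(g)$ with $g\in\wG$. By Theorem B(c), the corresponding element is $J_1({}^g\chi_u)$. Hence the $\chi_u$, for $u\in\UU/L$, form a $\wG$-transversal $\TT$. It is $E$-stable, and $E_{\chi_u}=D$. This proves (a).

Let $\sigma\in\cG$. By Theorem B(b), $J_D({}^\sigma\wh\chi_u)$ is induced from ${}^\sigma\wh\phi_u=\mu\,\wh\phi_{\sigma u}$. Restricting to $\cU\rtimes L$ and using the previous paragraph gives the first assertion of (b). If $\mu$ is trivial on $L_{\sigma u}$, then it is a linear character of $D$, and Theorem B(a) gives ${}^\sigma\wh\chi_u=\mu\,\wh\chi_{\sigma u}$.
\end{proof}

\begin{rem}\label{spin}
The character $\mu$ in Theorem A(b) cannot be avoided. Let $G=\mathrm{Spin}_7(q)$, with $q$ odd and not a square. The coroot lattice is $\{x\in\mathbb Z^3\mid x_1+x_2+x_3\text{ even}\}$. The map $x\mapsto(-1)^{(x_1+x_2+x_3)/2}$ defines a quadratic character of the split torus of $G$, with stabilizer $\mathfrak S_3\times\{\pm1\}$ in $W$. Extend it to $\theta\in\Irr(\bT^F)$, with orbit $\fo$. Then $H_\fo$ is split of type $\mathrm A_2$, and $L_\fo$ has order $2$ and induces the graph automorphism of the root system. For any $\sigma\in\cG$ there is $\lambda\in L$ with $\lambda\sigma\theta=\theta$, and $\lambda\sigma$ acts on the characters of $H_\fo\rtimes L_\fo$ through their values only.

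The two extensions of the trivial character are rational. Let $\phi$ be the unipotent character of degree $q^2+q$. Its multiplicity space in the permutation module on the flags of $H_\fo$ is the $2$-dimensional module of the Hecke algebra. On it, $T_{w_0}$ has eigenvalues $\pm q^{3/2}$ and induces the graph automorphism of the Hecke algebra. So the two eigenspaces afford the two extensions of $\phi$. These are therefore swapped whenever $\sigma(\sqrt q)=-\sqrt q$.

By Theorem B, such a $\sigma$ fixes both characters of $G$ belonging to $(\fo,1)$ and swaps the two belonging to $(\fo,\phi)$. A diagonal automorphism either fixes all four characters or swaps both pairs. Hence no product of $\sigma$ with a diagonal automorphism stabilizes a $\wG$-transversal in $\Irr(G)$.
\end{rem}

\end{document}
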